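\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\title[Admissible subcategories of the quintic del Pezzo threefold]
{Admissible subcategories of the quintic del Pezzo threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
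\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the quintic del Pezzo threefold has no phantom subcategories,
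and that all its exceptional objects are shifts of stable vector bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Semiorthogonal decompositions are a basic tool in the study of Fano varieties.
In dimension two, their components are under good control.
On a del Pezzo surface, every exceptional object is a shift of a sheaf
by Kuleshov--Orlov \cite{KO95}, and every nonzero admissible subcategory
has nonzero Grothendieck group by Pirozhkov \cite{Pir23}.

The second property fails for other varieties.

\begin{dfn}
Let $X$ be a smooth complex projective variety and let $\sD(X)$ be its bounded
derived category. A nonzero admissible subcategory $\sA\subset\sD(X)$ is a
\emph{quasi-phantom} if its Hochschild homology vanishes and $K_0(\sA)$ is finite.
It is a \emph{phantom} if moreover $K_0(\sA)=0$.
\end{dfn}

Phantoms were first constructed on varieties of general type
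\cite{GO13}, \cite{BBKS15}, and Krah found one on a rational surface \cite{Kra24}.
Whether a Fano threefold can contain a phantom is asked in
\cite[Problem 21]{EHKMPS}.
For Fano threefolds of Picard number one, the \emph{full} exceptional collections
are understood by the work of Polishchuk \cite{Pol11} and
Nordskova--Van den Bergh \cite{NV24}.
These results do not describe an arbitrary admissible subcategory,
or an exceptional object which is not known to lie in a full collection.

In this article, we settle both the phantom question and the question of whether
exceptional objects are sheaves for the \emph{quintic del Pezzo threefold},
the smooth linear section $\Gr(2,5)\cap\P^6$.

\begin{thm}\label{main}
Let $X$ be the quintic del Pezzo threefold over $\bC$.
\begin{enumerate}
\item Every nonzero admissible subcategory of $\sD(X)$ contains an object of
nonzero rank. In particular, $X$ has neither phantoms nor quasi-phantoms
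$($Theorem \ref{t phantom}$)$.
\item Every exceptional object of $\sD(X)$ is a shift of a $\mu$-stable vector
bundle $($Theorem \ref{t exceptional}$)$.
\end{enumerate}
\end{thm}

Since $K_0(X)\simeq\Z^4$, we obtain the following consequence.

\begin{cor}
A semiorthogonal decomposition of $\sD(X)$ has at most four nonzero components.
In particular, admissible subcategories of $\sD(X)$ satisfy both chain conditions.
\end{cor}

We do not treat other Fano threefolds, and we do not decide whether every
exceptional bundle on $X$ belongs to a full exceptional collection.

\subsection{Overview of the proof}

Let $\sA\subset\sD(X)$ be admissible. Take a very general anticanonical pencil,
with total space $\pi\colon Y\to\P^1$ and very general fibre $S$.
Each base point $x$ gives a section of $\pi$, with structure sheaf $\cO_x$.
The category $\sA$ induces an autoequivalence $T_{\sA}$ of $\sD(Y)$.
Away from the section $x$, the object $\cE:=T_{\sA}(\cO_x)$ is pulled back from $X$.
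We show that at most one cohomology sheaf of $\cE$ has positive rank.
There are four steps.

\begin{enumerate}
\item[(i)] The cohomology sheaves of a family of rigid complexes over $|-K_X|$
are locally free along the pencil (Section \ref{s rigid}).
Hence degrees on $\P^1$ can be computed by Riemann--Roch.
\item[(ii)] A spherical or semirigid object on $S$ determines a point of the
hyperbolic plane or of its boundary. Bridgeland stability of the object is
governed by the geodesic to this point (Section \ref{s stab}).
\item[(iii)] Three stable objects span a hyperbolic triangle. We bound the sum
of the slopes of their relative Hom complexes from below in terms of its area
(Section \ref{s degree}). The source of the bound is a Poincar\'e series of
weight $6$, each of whose terms contributes with the same sign.
\item[(iv)] Suppose that $\cE|_S$ is unstable. Summing the bounds of (iii) along a
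path of stability conditions, we find that the first Harder--Narasimhan factor
has larger slope along a second section $y$ than the last one.
This is impossible, because the cohomology sheaves of $\cE$ are trivial along $y$
(Section \ref{s main}).
\end{enumerate}

\begin{rem}
Several ingredients come from earlier work.
The study of $T_{\sA}(\cO_x)$ on an anticanonical divisor is Pirozhkov's method
for surfaces \cite{Pir23}.
The path in (iv) and Lemma \ref{l angle} are a version of the width-decreasing
flow of Bayer--Bridgeland \cite{BB17}.
In (i), we filter sheaves on a K3 surface over a function field, so that all
factors have Galois-invariant classes. This technique is used by Tanaka
\cite{Tan26} and Kanemitsu--Tanaka \cite{KT26} for generic members of pencils.
The series in (iii) is of Petersson's type, see \cite{Ben15}. Related forms occur
in the physics of K3 fibrations \cite{HM96}.
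The new points are the rigidity statement (i), the inequality (iii), and the
control of degrees in (iv).
\end{rem}

\subsection{Obstacles in dimension three}

Two difficulties have no counterpart for del Pezzo surfaces.

\medskip
\underline{Cohomologically trivial autoequivalences}:
On an elliptic curve, an autoequivalence acting trivially on cohomology sends
points to shifted points. On a K3 surface of Picard number one, such
autoequivalences contain a free group of infinite rank \cite{BB17}.
For this reason we work with a pencil rather than a single divisor.

\medskip
\underline{Special fibres}:
The pencil has nodal fibres and infinitely many fibres of Picard number two.
Over a single pencil, a family of spherical objects can be modified along such
a fibre. We exclude these modifications by using the whole anticanonical system.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
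\item The base field is $\bC$ unless stated otherwise. Functors are derived,
$E^\vee$ is the derived dual, and $\cH^j(E)$ is the $j$-th cohomology sheaf.
\item $X$ is the quintic del Pezzo threefold and $H$ is its hyperplane class.
Thus $H^3=5$ and $-K_X=2H$. The dual of the tautological bundle of rank two,
and each of its pullbacks, is denoted by $\cQ$.
\item $U:=|-K_X|\simeq\P^{22}$, and $\cS\subset X\times U$ is the universal member.
\item An object $E$ is \emph{rigid} if $\Ext^1(E,E)=0$.
An object on a K3 surface is \emph{almost rigid} if
$\Ext^{<0}(E,E)=0$, $\End(E)=\bC$ and $\ext^1(E,E)\le2$.
It is then \emph{spherical} or \emph{semirigid}, according as $\ext^1(E,E)$ is
$0$ or $2$.
\item $v(E)$ is the Mukai vector, so that $\chi(E,F)=-v(E)\cdot v(F)$.
\item For a divisor class $\xi$ on a K3 surface with a polarisation $H$ of
degree $10$, we set $\nu(\xi):=(\xi\cdot H)^2/10-\xi^2\ge0$.
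\end{enumerate}

\subsection{The quintic del Pezzo threefold}

\begin{thm}\label{t facts}
\begin{enumerate}
\item $(\cO_X,\cQ,\cO_X(1),\cQ(1))$ is a full exceptional collection,
and $\Aut X\simeq\mathrm{PGL}_2$.
\item A polarised K3 surface of degree $10$ is isomorphic to a member of $U$ if and
only if it has no class $\xi$ with $0<\nu(\xi)\le2$.
Polarised isomorphisms between smooth members are induced by $\Aut X$.
\item A very general member of $U$ has Picard group $\Z H$.
A very general singular member has exactly one node, and its minimal resolution
has Picard group $\Z H\oplus\Z C_0$, where $C_0$ is the exceptional curve.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite{Orl91}, \cite[\S6.1]{Kuz06} and \cite{MU83}.
Assertion (2) is Mukai's description of K3 surfaces of genus $6$, see
\cite[\S2]{GLT15} and \cite[\S2]{DK18}. Up to sign and multiples of $H$, the excluded
classes have $(\xi^2,\xi\cdot H)=(0,1),(0,2),(0,3),(0,4),(2,5)$ or $(-2,0)$.
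For (3), apply the Noether--Lefschetz theorem for class groups \cite{RS09} to $X$
and to the anticanonical model of the blowup of $X$ at a general point.
This model is a small contraction of the blowup.
\end{proof}

\subsection{Twists}

Let $\sA\subset\sD(X)$ be admissible. The restriction functor
$\iota\colon\sA\boxtimes\sD(U)\to\sD(\cS)$ is spherical.
That is, if $\iota^R$ is its right adjoint, then
\[
T_{\sA}:=\Cone(\iota\iota^R\to\mathrm{id})
\]
is an autoequivalence. Moreover $T_{\la\sA_1,\sA_2\ra}\simeq T_{\sA_1}T_{\sA_2}$.
See \cite[\S2]{Add16} and \cite[\S4]{HLS16}.
These functors are given by kernels on $\cS\times_U\cS$, so they act on perfect
complexes after any base change of $U$.
Duality conjugates $T_{\sA}$ to $T_{\sA^\vee}^{-1}$.

We write $T_\cO$ and $T_\cQ$ for the twists of $\la\cO_X\ra$ and $\la\cQ\ra$,
and we set $L:=-\otimes\cO(H)$.
Let $G$ be the group generated by $T_\cO$, $T_\cQ$, $L$ and $[1]$.
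The twist of $\sD(X)$ is $-\otimes\cO(-\cS)[2]$. Hence Theorem \ref{t facts}(1) gives
\begin{equation}\label{e helix}
(T_\cO T_\cQ L)^2\simeq-\otimes\cO_U(-1)[2].
\end{equation}
An exceptional object of $\sD(X)$ restricts to a spherical object on every member
of $U$.

\subsection{Mukai's lemma}

\begin{lem}[{\cite[\S2]{Muk87}, \cite[\S2]{BB17}}]\label{l Mukai}
\begin{enumerate}
\item Let $A\to E\to B$ be a triangle of perfect complexes on a member of $U$, with
$\Hom(A,B)=0$. Then $\ext^1(A,A)+\ext^1(B,B)\le\ext^1(E,E)$.
\item Let $E$ be an almost rigid object on a K3 surface. Consider its stable factors
for a Bridgeland stability condition, or the Gieseker stable factors of its
cohomology sheaves. They are almost rigid, and at most one of them, counted with
multiplicity, is semirigid.
\end{enumerate}
\end{lem}

The proof of (1) uses only Serre duality, so it applies to singular members.
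We also use that a rigid torsion-free sheaf on a K3 surface is locally free, and that
a spherical bundle on a K3 surface of Picard number one is $\mu$-stable
\cite[Propositions 3.3 and 3.14]{Muk87}.

\section{Families of rigid complexes}\label{s rigid}

\subsection{Nodal members}

\begin{lem}\label{l node}
Let $S$ be a member of $U$ over an algebraically closed field.
Assume that its only singularity is a node and that $\Cl S=\Z H$.
Let $A\xrightarrow{i}E\xrightarrow{q}B\xrightarrow{u}A[1]$ be a triangle in $\sD(S)$
such that $E$ is perfect and rigid, and $\Hom(A,B)=0$.
Then $A$ and $B$ are perfect and rigid.
\end{lem}

\begin{proof}
The singularity category of the completed node is the category of
finite-dimensional vector spaces. Its generator is the non-free reflexive module of
rank one. Let $m(F)$ be the dimension of the image of $F\in\sD(S)$ in this category.
The parity of $m(F)$ is the class of $\det F$ in the local class group $\Z/2$.
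Since $\Cl S=\Z H$, the number $m(F)$ is always even.

The map $u$ is invertible in the singularity category. Set $m:=m(A)=m(B)$.
Using $u$, we regard the images $R_A$ and $R_B$ of $\End(A)$ and $\End(B)$ as
subalgebras of one matrix algebra $\mathrm{Mat}_m$.

We first show $R_A+R_B=\mathrm{Mat}_m$.
The cone of $B^\vee\otimes A\to R\mathcal{H}om(B,A)$ computes the morphisms in the
singularity category \cite[Chapter 6]{Buc21}. By Serre duality, we get an exact sequence
\[
\Ext^1(B,A)\to\mathrm{Mat}_m\to H^2(S,B^\vee\otimes A)\simeq\Hom(A,B)^*=0.
\]
Take $f\in\Ext^1(B,A)$. Since $E$ is rigid, $ifq=0$, and so $fq=ug$ for some
$g\colon E\to B$. As $gi=0$, we have $g=\beta q$ with $\beta\in\End(B)$.
Then $(f-u\beta)q=0$, so $f=u\beta+\alpha u$ with $\alpha\in\End(A)$.
This proves the equality.

We next show $\dim R_A\le m^2/2$.
Let the simple $\End(A)$-modules have dimensions $a_j$, and multiplicities $e_j$ in the
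$m$-dimensional module. Each $e_j$ is the rank of a primitive idempotent.
Hence it is $m(A')$ for a direct summand $A'$ of $A$, and it is even.
The algebra $R_A$ preserves a composition series, so
\[
\dim R_A\le\frac{m^2-\sum e_ja_j^2}{2}+\sum_{e_j>0}a_j^2\le\frac{m^2}{2}.
\]
The same bound holds for $R_B$. Both algebras contain the identity, so $m=0$.
Thus $A$ and $B$ are perfect, and they are rigid by Lemma \ref{l Mukai}(1).
\end{proof}

\subsection{Galois-invariant filtrations}

Let $S$ be a member of $U$ over a field $\kappa$, and take $E\in\sD(S)$.
Filter $E$ by its cohomology sheaves, and these by their torsion and Gieseker
Harder--Narasimhan filtrations. In each semistable factor, repeatedly take the largest
subsheaf whose $\kappa$-stable factors are all isomorphic to a given stable subsheaf.
We call the resulting sheaves the \emph{blocks} of $E$.
Each step is a triangle $A[-j]\to E'\to E''$ in which $A$ is a block and
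\begin{equation}\label{e block}
\Ext^{\le0}(A[-j],E'')=0.
\end{equation}

We consider the following three situations.
\begin{enumerate}
\item[(a)] $\kappa=\bar\kappa$, $S$ is smooth, and $\Pic S=\Z H$.
\item[(b)] $\kappa=\bar\kappa$, and $S$ is a nodal member as in
Theorem \ref{t facts}(3).
\item[(c)] $S$ is smooth, $\Pic S_{\bar\kappa}=\Z H\oplus\Z\xi\oplus\Z\xi'$ with
$(\xi-\xi')^2=-6$, and the Galois group acts through the group of order two
exchanging $\xi$ and $\xi'$.
\end{enumerate}

\begin{lem}\label{l blocks}
In each of \textup{(a)--(c)}, let $A$ be a block of a rigid perfect complex.
Then $A_{\bar\kappa}$ is a direct sum of perfect spherical sheaves with
Galois-invariant determinants. If $A$ has positive rank, then it is locally free.
\end{lem}

\begin{proof}
By Lemmas \ref{l Mukai} and \ref{l node}, $A$ is perfect and rigid, so $v(A)^2<0$.
Let $F$ be its $\kappa$-stable factor. As $v(A)$ is a multiple of $v(F)$, we have
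$v(F)^2<0$.

In case (a), $F$ is spherical. Hence $A$ is a sum of copies of $F$.

In case (b), $F$ has positive rank because $v(F)^2<0$.
Let $A'$ be the reflexive hull of $A$, and apply Lemma \ref{l node} to
$(A'/A)[-1]\to A\to A'$. The finite length sheaf $A'/A$ is perfect and rigid, hence zero.
Thus $A$ is perfect and reflexive, and therefore locally free.
Its saturated subsheaf $F$ is reflexive.
Let $\wt F$ be the pullback of $F$ to the resolution, modulo torsion.
It is a vector bundle, globally generated along $C_0$, with derived pushforward $F$
\cite{AV85}. Thus it is simple and $v(\wt F)=v(F)+bC_0$ for some $b\in\Z$.
The inequality $-2\le v(F)^2-2b^2$ gives $b=0$.
Hence $F$ is a spherical vector bundle, and $A$ is a sum of copies of $F$.

In case (c), $F_{\bar\kappa}$ is a direct sum of conjugate stable sheaves.
Their Mukai vectors are $v_0\pm\frac k2(\xi-\xi')$, where $v_0$ is proportional to $v(F)$
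and $k\ge0$ is an integer. Their squares are $v_0^2-\frac32k^2\ge-2$.
So they are spherical and $k\le1$. If $k=0$, they are isomorphic and we are done.

Assume $k=1$. There are two stable factors $F_1$ and $F_2$, with
$\ext^1(F_1,F_2)=1$. Let $P_1$ and $P_2$ be their non-split extensions in the two
directions. These are spherical, with invariant Mukai vector.
From $\chi(P_i,F_j)=1$ we get $\Ext^1(P_i,F_j)=\Ext^1(F_j,P_i)=0$.
So the $P_i$ are projective and injective in the finite length category generated by
$F_1$ and $F_2$. Every object there is a quotient of a sum of the $P_i$, so it is either
semisimple or has some $P_i$ as a direct summand. Thus
\[
A_{\bar\kappa}\simeq P_1^{a_1}\oplus P_2^{a_2}\oplus F_1^{b_1}\oplus F_2^{b_2}.
\]
Galois invariance gives $b_1=b_2$, and rigidity then gives $b_1=b_2=0$.
\end{proof}

\subsection{Local freeness in codimension one}

\begin{prop}\label{p rigid}
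Let $\fE$ be a perfect complex on $\cS$ whose fibres over $U$ are rigid.
Let $Z\subset U$ be the image of the locus where some $\cH^j(\fE)$ is not locally free.
Then $Z$ has codimension at least two.
\end{prop}

\begin{proof}
The set $Z$ is closed, and $Z\ne U$ by case (a) of Lemma \ref{l blocks}.
We begin with the following assertion.

\begin{enumerate}
\item[$(\star)$] Let $u\in Z(\kappa)$ be a point whose fibre $S$ is as in (a), (b) or (c).
Let $R$ be a complete discrete valuation ring with residue field $\bar\kappa$.
Let $\Spec R\to U$ extend $u$, and assume that the Galois-invariant line bundles on
$S_{\bar\kappa}$ extend to $\cS_R$. Then the generic point of $\Spec R$ maps to $Z$.
\end{enumerate}

For a spherical sheaf $F$, the trace $\Ext^2(F,F)\to H^2(\cO)$ is bijective.
It carries the obstruction to deforming $F$ to the obstruction to deforming $\det F$
\cite{HT10}. By Lemma \ref{l blocks}, every block of $E:=\fE_u$ therefore extends to an
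$R$-flat sheaf on $\cS_R$.
By \eqref{e block} and Serre duality, $\Ext^{\ge2}(E'',A[-j])=0$.
So the extension classes extend as well, by cohomology and base change.
We obtain a deformation of $E_{\bar\kappa}$ together with its filtration.
It is isomorphic to $\fE_R$, because $\Ext^1(E,E)=0$ allows us to lift the identity.

Suppose that the generic point does not map to $Z$.
Then $\cH^j(E)$ has the same rank as $\cH^j(\fE)$.
Also there is no torsion block, since one would give a torsion subsheaf on the generic
fibre. Thus each $\cH^j(E)$ is locally free of the generic rank.
As $\cS$ is reduced, this means $u\notin Z$. Hence $(\star)$ holds.

By $(\star)$ in cases (a) and (b), the geometric generic fibre over a divisorial
component of $Z$ is smooth and has Picard number at least two.
By Theorem \ref{t facts}(2), such a component $D$ is the closure of the locus of smooth
members containing a fixed primitive lattice $\Z H\oplus\Z\xi$, and $\nu:=\nu(\xi)>2$.
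Suppose that $D$ exists, and choose it with $\nu$ maximal.

Define an even lattice $P=\Z H\oplus\Z\xi\oplus\Z\xi'$ by
\[
\xi'\cdot H=\xi\cdot H,\qquad \xi'^2=\xi^2,\qquad \xi\cdot\xi'=\xi^2+3.
\]
We have
\[
\nu(a\xi+b\xi')=\tfrac14(4\nu-6)(a+b)^2+\tfrac32(a-b)^2.
\]
Thus $P$ has signature $(1,2)$, and this number exceeds $2$ unless $a=b=0$.
Embed $P$ primitively in the K3 lattice.
By \cite[\S1.14]{Nik80}, the involution exchanging $\xi$ and $\xi'$ extends to an
isometry $\gamma$ of the K3 lattice.
After composing with the reflection in a vector of square $2$ in $P^\perp$ if necessary,
$\gamma$ preserves a component of the period domain of $P^\perp$.

By Theorem \ref{t facts}(2), a very general point of this component is the period of a
member of $U$. Join it to its image under $\gamma$ by a general path.
By the Torelli theorem and the connectedness of $\Aut X$, the path gives a loop in an
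irreducible subvariety of $D$ whose monodromy exchanges $\xi$ and $\xi'$.
Over a finite extension of the function field of this subvariety, we get a point $u$
of $D$ as in (c).

Let $D'$ be the divisor attached to the primitive lattice $\Z H\oplus\Z(\xi+\xi')$.
Apply $(\star)$ to a discrete valuation ring which dominates $D'$ along the branch where
$\xi+\xi'$ extends. We get $D'\subset Z$.
But $\nu(\xi+\xi')=4\nu-6>\nu$, which contradicts the choice of $D$.
\end{proof}

Fix an admissible subcategory $\sA$ and an exceptional object $E_X$ of $\sD(X)$.
Let $\wh G$ be the group generated by $G$, $T_{\sA}$ and $T_{\sA^\vee}$.
It is countable and normalised by duality.

\begin{lem}\label{l kernel}
The cohomology sheaves of the kernel $P$ of any $g\in\wh G$ are locally free outside a
subset of codimension at least two in $\cS\times_U\cS$.
\end{lem}

\begin{proof}
Localise at a point of $U$ of codimension at most one. For $k\gg0$, the sheaf
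\[
\mathrm{pr}_{2*}\bigl(\cH^j(P)\otimes\mathrm{pr}_1^*\cO(k)\bigr)=\cH^j(g\cO(k))
\]
is locally free by Proposition \ref{p rigid}.
So $\cH^j(P)$ is flat over the second factor, and hence over $U$.
It is therefore locally free at the generic point of the fibre.
Over the geometric generic point of $U$, the restriction of $P$ to a fibre of
$\mathrm{pr}_2$ is semirigid. By Lemma \ref{l Mukai}(2), its cohomology sheaves are
locally free outside a finite set. Together these two statements prove the lemma.
\end{proof}

\subsection{A very general pencil}

\begin{nota}\label{n pencil}
Take a very general line $\P^1\subset U$, and let $\pi\colon Y\to\P^1$ be the
restriction of $\cS$. The projection $\rho\colon Y\to X$ is the blowup of the base
curve $C$. A point $x\in C$ gives a section of $\pi$, with structure sheaf $\cO_x$.
We write $k(x)$ for the skyscraper sheaf at $x$.

Fix a very general $x\in C$. An object of $\sD(Y)$ is \emph{standard} if it lies in the
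$\wh G$-orbit of $\cO_Y$, $\cQ$, $\rho^*E_X$, $\rho^*E_X^\vee$ or $\cO_x$.
Standard objects form a countable set.
By \eqref{e helix}, it is closed under twists by $\pi^*\cO(1)$, and hence under duality.

Set $\RHom_\pi:=\pi_*R\mathcal{H}om$, and fix a very general fibre $S$.
Then $\Pic S=\Z H$, and the cohomology sheaves of $\RHom_\pi$ of standard objects
commute with restriction to $S$.
The restrictions of $\cE,\cF,\dots$ to $S$ are written $E,F,\dots$.
They are almost rigid.
Finally, fix a very general $y\in C$.
\end{nota}

We keep this notation for the rest of the article.
By Proposition \ref{p rigid}, a standard object with spherical restriction has locally
free cohomology sheaves on $Y$.
Off the diagonal, $\cS\times_U\cS\to X\times X$ is a projective bundle, and our pencil
is a very general line in its very general fibre over $(x,y)$.
By Lemma \ref{l kernel}, every standard object has locally free cohomology sheaves
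near the section $y$.

\begin{lem}\label{l standard}
Let $\cF$ be in the $G$-orbit of $\cO_Y$ or $\cQ$, and let $\cE$ be standard.
\begin{enumerate}
\item If $E\simeq F$, then $\cE\simeq\cF\otimes\pi^*\cO(m)$ for some $m$.
\item If $\RHom(F,E)$ lies in a single degree, then $\RHom_\pi(\cF,\cE)$ and
$\RHom_\pi(\cE,\cF)$ are shifts of vector bundles.
\item If $g\in\wh G$ sends $k(x)$ to a skyscraper sheaf on $S$, then there are integers
$c$ and $m$ such that $g\cO_Y(k)\simeq\cO_Y(k+c)\otimes\pi^*\cO(m)$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\cF$ is $\cO_Y$ or $\cQ$. Let $T$ be its twist.

We start with (1). The object $\cE$ is a vector bundle.
Since $TE\simeq E[-1]$, the locally free sheaf $\cH^0(T\cE)$ is zero.
So the evaluation map $\pi^*\cH^0\RHom_\pi(\cF,\cE)\otimes\cF\to\cE$ is a surjection
of vector bundles of the same rank. This gives (1).

We turn to (2). If $\cE=g\cO_x$, it suffices to note that $g^{-1}\cF$ has locally free
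cohomology sheaves. Assume that $E$ is spherical.
Set $W:=\RHom_\pi(\cF,\cE)$, and let $d$ be the largest degree with $\cH^d(W)\ne0$.
The cone of $T^k\cE\to T^{k+1}\cE$ is $\pi^*W(-k)\otimes\cF[1-k]$. Hence
\[
\cH^{d+k-1}(T^{k+1}\cE)\simeq\pi^*\cH^d(W)(-k)\otimes\cF\qquad(k\gg0).
\]
So $\cH^d(W)$ is locally free, and $d$ is the degree in which $\RHom(F,E)$ lies.
The same holds for $\RHom_\pi(\cF^\vee,\cE^\vee)$, which is $W^\vee$ up to twist and
shift. Thus $W$ has Tor-amplitude $[d,d]$.

Finally we prove (3). The object $g\cO_Y(k)$ has locally free cohomology sheaves, and its
derived fibre at some point of $S$ is one-dimensional. So it is a line bundle.
The assertion follows because $g$ preserves $\RHom_\pi(\cO_Y(k),\cO_Y(k+1))$.
\end{proof}

\subsection{Slopes}

Set $\Lambda:=H^{\mathrm{even}}(Y,\R)$, and let $\e$ be multiplication by the class of a
fibre. Then $\e^2=0$, and $\Lambda$ is free over $\R[\e]$ with basis $1,H,H^2$.
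Set $\tau:=1+\e/2$ and $\bar\e:=-\e$. Riemann--Roch defines a pairing on $\Lambda$ with
\[
\la\cE,\cF\ra=\tau\cdot\bigl(\operatorname{rank}\RHom_\pi(\cE,\cF)
+\e\deg\RHom_\pi(\cE,\cF)\bigr).
\]
Since $\omega_\pi\simeq\pi^*\cO(1)$, Serre duality shows that it is Hermitian, and
antilinear in the first variable. The group $\wh G$ acts unitarily.
If $f$ is the class of an object $\cF$ in the $G$-orbit of $\cO_Y$ or $\cQ$, then
$\la f,f\ra=2$, and the twist $T_\cF\in G$ satisfies
\begin{equation}\label{e twist}
T_\cF^{\pm1}(v)=v-\tau^{\mp1}\la f,v\ra f.
\end{equation}

The \emph{slope} of a unit $r+\e d$ is $d/r$.
We write $a(v,w)$ for the slope of $\la v,w\ra$, and we set
\[
D(v_1,v_2,v_3):=a(v_1,v_2)+a(v_2,v_3)+a(v_3,v_1).
\]
The function $a$ is antisymmetric, and $D$ does not change when the $v_i$ are
multiplied by units.

For standard objects with $\Hom(E,F)\ne0$, let $m(\cE,\cF)$ be the largest slope of a
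subbundle of $\cH^0\RHom_\pi(\cE,\cF)/\text{torsion}$. Then
\begin{equation}\label{e compose}
m(\cE,\cE'')\ge m(\cE,\cE')+m(\cE',\cE'')
\end{equation}
whenever $\Hom(E,E')\otimes\Hom(E',E'')\to\Hom(E,E'')$ is injective.
We allow formal twists by $\pi^*\cO(c)$ with $c\in\R$. They shift $a$ and $m$ by $\pm c$.

\section{Stability conditions}\label{s stab}

\subsection{The hyperbolic plane}

We recall some results of \cite{Bri08}. See also \cite[\S2]{BB17}.
Let $V=\Lambda/\e\Lambda$ be the real numerical Grothendieck group of $S$.
The form $\chi$ on $V$ has signature $(1,2)$.
For $z\in\bC$, set $w_z:=(1,zH,5z^2)$.

A nonzero $v$ with $\chi(v,v)\ge0$ lies in one of two opposite cones.
It determines a point $p(v)$ of the closure of the upper half-plane $\fh$, namely
a root of $\chi(w_z,v)=0$. We write $p(F)$ for $p(v(F))$.
A spherical class $(r,dH,s)$ with $r>0$ gives the \emph{hole} $d/r+i/(\sqrt5\,r)$.
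An integral isotropic class gives a \emph{cusp}, and $p(k(x))=\infty$.

Let $\Omega$ be the quotient of the distinguished component of the space of stability
conditions by $\wt{\mathrm{GL}}{}_2^+(\R)$.
We represent each point by a stability condition with central charge
$-\chi(w_z,\cdot)$, and we write $\phi$ for its phases.
The map $\sigma\mapsto z$ is a covering of $\fh\setminus\{\text{holes}\}$.
We speak of geodesics and angles at $\sigma$ by means of this map,
and we lift paths starting at $\sigma$ without comment.
We use the following facts.

\begin{enumerate}
\item[(S1)] For a stable almost rigid object $F$, the number $\pi\phi(F)-\pi/2$ is,
modulo $2\pi$, the direction at $\sigma$ of the geodesic towards $p(F)$ or the opposite
direction. The first case occurs exactly when $v(F)$ is in the cone of $v(k(x))$.
This is a direct computation with the central charge.
\item[(S2)] The \emph{geometric chamber}, where all skyscraper sheaves are stable of the
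same phase, maps bijectively to the complement of the vertical segments joining the holes
to the real axis. Its stable objects of that phase are the skyscrapers and the objects
$F[1]$, where $F$ is a $\mu$-stable bundle with $c_1(F)/r(F)=(\Re z)H$.
\item[(S3)] Let $E$ be almost rigid. For $\beta\ll0$ and then $\omega\gg0$, the
Harder--Narasimhan filtration of $E$ at the geometric point $\beta+i\omega$ is the
filtration by cohomology sheaves, refined by their torsion and Gieseker filtrations
\cite[\S14]{Bri08}.
\item[(S4)] The stable factors of a given object change only finitely often along a
compact geodesic segment. Near $\sigma_*$, they are computed inside the abelian
categories of $\sigma_*$-semistable objects of fixed phase.
\end{enumerate}

A \emph{wall} is a complete geodesic containing two distinct holes or cusps.
A point is \emph{general} if it lies on no wall.

\begin{lem}\label{l visible}
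Let $F$ be almost rigid and $\sigma$-semistable. If the open segment from $\sigma$ to
$p(F)$ contains no hole, then $F$ is $\sigma$-stable.
Consequently, a stable $F$ remains stable along any path for which these segments
contain no hole.
\end{lem}

\begin{proof}
By (S1), the points of the stable factors lie on the geodesic through $\sigma$ and
$p(F)$. Factors on the same ray from $\sigma$ have classes in the same cone.
Two such classes have $\chi>0$ unless both are isotropic, while non-isomorphic stable
objects of equal phase have $\chi\le0$.
By Lemma \ref{l Mukai}(2), each ray carries at most one stable factor up to isomorphism.

If both rays occur, the factor on the ray of $p(F)$ gives a hole strictly between
$\sigma$ and $p(F)$. So there is only one factor, and $F$ is stable because it is simple.
The last assertion follows since stability is open and semistability is closed.
\end{proof}

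A \emph{lifted hole} is a component of the preimage in $\Omega$ of a small punctured
disc around a hole. A \emph{lifted cusp} is defined in the same way using a small
horoball. We regard $p(\cO_S)$, $p(\cQ|_S)$ and $\infty$ as lifted through the geometric
chamber.

\begin{lem}\label{l action}
The group $G$ acts on $\Omega$, with the following properties.
\begin{enumerate}
\item For $F=\cO_S$ or $\cQ|_S$, the object $F$ is stable on the lifted hole $p(F)$, and
$T_F$ rotates this lifted hole anticlockwise by $\pi$.
\item Every lifted hole is a $G$-translate of one of these two.
Every lifted cusp is a $G$-translate of $\infty$.
\item Let $F$ be almost rigid and $\sigma$-stable. Then the open segment from $\sigma$ to
$p(F)$ contains no hole. If its lift ends at the $g$-translate of $p(\cO_S)$, $p(\cQ|_S)$
or $\infty$, then $g^{-1}F$ is a shift of $\cO_S$, $\cQ|_S$ or a skyscraper, respectively.
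\end{enumerate}
\end{lem}

\begin{proof}
We first prove (1). On the vertical line above $p(F)$, the objects $F[1]$ and $k(x')$ are
stable of equal phase for all $x'\in S$.
By Lemma \ref{l visible}, $F$ is stable on the whole lifted hole.
Let $\sigma$ be a point just to the left of this line.
The universal extension $T_Fk(x')$ of copies of $F[1]$ by $k(x')$ is $\sigma$-stable.
Hence $T_F^{-1}\sigma$ is geometric, and in particular $T_F$ preserves $\Omega$.
As $T_F$ acts on $\fh$ by the half-turn about $p(F)$, the point $T_F^{-1}\sigma$ lies just
to the right of the segment below $p(F)$. This proves (1).

For (2), consider the region
\[
-\tfrac25\le\Re z\le\tfrac35,\qquad |z|^2\ge\tfrac15,\qquad
|z-\tfrac12|^2\ge\tfrac1{20}.
\]
Its sides are paired by $L$, $T_\cO$ and $T_\cQ$, and it is a fundamental domain by
Poincar\'e's polygon theorem.
It lies in $\Im z\ge1/5$, so its only holes are $p(\cO_S)$ and $p(\cQ|_S)$.
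By (1), the same elements pair the sides of its lift to the geometric chamber.
So the translates of this lift cover the connected space $\Omega$, and (2) follows.

For (3), suppose that the segment contains a hole, and take the one nearest to $\sigma$.
By (1), (2) and Lemma \ref{l visible}, it is the point of a $\sigma$-stable spherical
object $F'$. After a shift, $F'$ has the phase of $F$. Then $\chi(F,F')>0$, which is
impossible. So there is no hole, and $F$ stays stable along the whole segment.
We conclude by (1) and (S2), since a stable spherical object is determined up to shift by
its class.
\end{proof}

\subsection{Crossing a wall}

Let $\sigma_*$ lie on exactly one wall $\ell$.
Let $F$ and $F'$ be $\sigma_*$-stable almost rigid objects of equal phase, not both
semirigid, whose points lie on opposite rays of $\ell$.
Consider the side of $\ell$ on which $\phi(F)<\phi(F')$.
A \emph{Kronecker object} is an almost rigid object which is built from $F$ and $F'$
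by extensions and is stable on this side near $\sigma_*$.

\begin{lem}\label{l Kronecker}
\begin{enumerate}
\item Each Kronecker object $M$ is an extension $0\to F^k\to M\to F'^{k'}\to0$.
The map $M\mapsto p(M)$ is a bijection onto the holes and cusps of $\ell$.
The phases increase as we go outwards along the ray of $F$ and then inwards along the
ray of $F'$.
\item Let $M$ be on the ray of $F$ and $M'$ on the ray of $F'$, not both semirigid.
If $\Hom(M,M')=0$, then $M=F$ and $M'=F'$.
\item If semirigid Kronecker objects exist, assume that a standard extension of one of
them is given. Then all Kronecker objects have standard extensions, including the given
one, which satisfy the following after formal twists:
\begin{itemize}
\item $m(\cF,\cM)\ge0$ for $M\ne F'$, and $m(\cM,\cF')\ge0$ for $M\ne F$;
\item $a(\cF,\cF')=-\frac12$;
\item $a(\cM,\cM')\ge\frac12$ if $M$ and $M'$ are on one ray and $\phi(M)<\phi(M')$,
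with equality if they are consecutive.
\end{itemize}
\end{enumerate}
\end{lem}

\begin{proof}
The complex $\RHom(F',F)$ lies in degree one. Let $N$ be its dimension.

Assume first that $F$ and $F'$ are spherical. Then $N\ge3$, and the holes of $\ell$ form
the orbit of $p(F)$ and $p(F')$ under the two half-turns.
Extensions as in (1) are the representations of the Kronecker quiver with $N$ arrows,
and they are closed under subobjects.
The indecomposable preprojective and preinjective representations are stable.
They account for the holes on the ray of $F$ and on the ray of $F'$, respectively.
Since a stable spherical object is determined by its class, (1) follows.
By the reflection functors \cite{BGP73}, a preprojective indecomposable maps
non-trivially to a preinjective one unless both are simple. This gives (2).

If one of $F$ and $F'$ is semirigid, it occurs at most once in a Kronecker object.
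The Kronecker objects are then $F$, $F'$ and the universal extension, which is a twist
of the semirigid one by the spherical one. Now (1) and (2) are immediate.

It remains to prove (3). Standard extensions $\cF$ and $\cF'$ exist by
Lemma \ref{l action}(3) and the last paragraph.
By Lemma \ref{l standard}(2), $\mathcal N:=\RHom_\pi(\cF',\cF)[1]$ is a vector bundle.
We twist so that it has degree zero.
The reflection functors are functorial in the space of arrows, so they can be applied over
$\P^1$. They give each Kronecker object an extension
\[
\pi^*W\otimes\cF\to\cM\to\pi^*W'\otimes\cF'
\]
with vector bundles $W$ and $W'$.
On the ray of $F$, these objects start from $\cP_{-1}=\cF'[-1]$ and $\cP_0=\cF$, and they
fit into triangles
\[
\cP_{i-1}\to\pi^*\mathcal N_i^\vee\otimes\cP_i\to\cP_{i+1}.
\]
Here $\mathcal N_i=\RHom_\pi(\cP_{i-1},\cP_i)$ is alternately $\mathcal N$ and
$\mathcal N^\vee$. Thus $\cP_{i+1}=T_{\cP_i}^{-1}\cP_{i-1}[1]$ is standard, and
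$\deg W=\deg W'=0$ by induction. The other ray is dual.
This proves the inequalities for $m$.

The class of $\cM$ is $k[\cF]+k'[\cF']$.
We have $\la\cF',\cF\ra=-\tau N$, and hence $a(\cF,\cF')=-\frac12$. Moreover
\[
\la\cM,\cM'\ra=\tau\,e(M,M')+\tau^{-1}e(M',M),
\]
where $e$ is the Euler form of the quiver, with one loop at a semirigid vertex.
For $M$ and $M'$ as in the last item, $e(M,M')+e(M',M)=\chi(M,M')>0$.
Also $e(M',M)\le0$ because $\Hom(M',M)=0$, with equality for consecutive objects.
The last item follows.
\end{proof}

\section{A degree inequality}\label{s degree}

\subsection{A Poincar\'e series}

A \emph{frame} is an $\R$-linear section $s\colon V\to\Lambda$ with
$\la sv,sw\ra=\chi(v,w)$, taken up to scalars in $1+\R\e$.
Two frames differ by $\e B$, where $B$ is a symmetric endomorphism of $V$, defined up to
scalars. Thus frames form an affine space under the five-dimensional space $\Sigma$ of
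traceless symmetric endomorphisms. The group $G$ acts by $s\mapsto gsg^{-1}$.
We write $v\otimes v$ for the endomorphism $\chi(v,\cdot)v$.

Let $\delta$ be a spherical class of positive rank.
Take a disc coordinate $\zeta$ on $\fh$ centred at $p(\delta)$.
Let $u(\zeta)$ be the multiple of $w_z$ with $\chi(u(\zeta),\delta)=\sqrt2$. Then
\[
u(e^{i\theta})=\delta/\sqrt2+e_1\cos\theta+e_2\sin\theta,
\]
where $e_1,e_2\in\delta^\perp$ are orthogonal and $\chi(e_i,e_i)=-1$.
Define a closed $\Sigma$-valued form by
\[
\eta_\delta:=-\frac2{3\pi}\Re\Bigl(u(\zeta)\otimes u(\zeta)\frac{d\zeta}{i\zeta}\Bigr).
\]
Integrating over the unit circle, we find
\begin{equation}\label{e residue}
\oint\eta_\delta\equiv-\delta\otimes\delta\pmod{\text{scalars}}.
\end{equation}

In the coordinate $z$, we have
$\eta_\delta=\Re\bigl(c\,\chi(w_z,\delta)^{-3}\,w_z\otimes w_z\,dz\bigr)$,
with $c$ independent of $\delta$.
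If $\delta$ has rank $r$ and $p=p(\delta)$, then $\chi(w_z,\delta)=5r(z-p)(z-\bar p)$.
There are at most $r$ holes of rank $r$ over a half-open unit interval.
So $\sum_\delta|\chi(w_z,\delta)|^{-3}$ converges locally uniformly away from the holes,
and it is $O((\Im z)^{-5})$ as $\Im z\to\infty$.

Thus $\eta:=\sum_\delta\eta_\delta$ is a closed $G$-equivariant form on $\Omega$.
It decays exponentially at $\infty$, because $\sum_\delta\chi(w_z,\delta)^{-3}$ is
periodic, holomorphic for $\Im z>1$, and tends to zero.

We now construct a frame at $\infty$. On $\Lambda$ we have $H^3=\e H^2/2$.
So multiplication by $H_0:=H-\e/6$ is skew-adjoint, and $H_0^3=0$.
For a suitable $e=1+c'\e H$ with $c'\in\R$, we have $\la e,H_0e\ra=0$.
The pairing is then real on the real span of $e$, $H_0e$ and $H_0^2e$.
This span defines a frame which is fixed by $L=(1+\e/6)\exp(H_0)$.
Conversely, any $L$-fixed frame $s$ satisfies $s(Hv)=H_0s(v)$.

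\begin{prop}\label{p frame}
There is a $G$-equivariant map $\sigma\mapsto s_\sigma$ from $\Omega$ to the space of
frames such that $ds=\eta$.
\end{prop}

\begin{proof}
The space $\Omega$ is simply connected \cite[Theorem 1.3]{BB17}.
So the solutions of $ds=\eta$ form an affine space $\mathbb A$ under $\Sigma$, on which
$G$ acts. We look for a fixed point.

Let $F$ be $\cO$ or $\cQ$, with class $\delta$.
By \eqref{e twist}, $T_F^2$ translates frames by $-\delta\otimes\delta$.
By Lemma \ref{l action}(1), it moves $\sigma$ once anticlockwise around $p(\delta)$.
So \eqref{e residue} shows that $T_F^2$ acts trivially on $\mathbb A$.
By \eqref{e helix}, so does the square of $\Phi:=T_\cO T_\cQ L$.
Hence $G$ acts through three involutions $T_\cQ$, $T_\cO$ and $\Phi$, whose product is $L$.

Each of them acts on $\fh$ as a half-turn, so its $(-1)$-eigenspace on $\Sigma$ has
dimension two. The cocycles of $\Z/2*\Z/2*\Z/2$ with values in $\Sigma$ therefore form a
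space of dimension six. As $\Sigma$ has no invariants, the coboundaries form a subspace of
dimension five.

Evaluation at $L$ maps cocycles to the line $\Sigma/(L-1)\Sigma$, and it kills
coboundaries. This line is detected by pairing with $v_\infty\otimes v_\infty$, where
$v_\infty:=v(k(x))$. That tensor is not fixed by $T_\cQ$.
So some cocycle which vanishes on $T_\cO$ and $\Phi$ has nonzero image.
Thus the kernel of the evaluation consists exactly of the coboundaries.

It remains to see that $L$ has a fixed point on $\mathbb A$.
A solution is determined by its limit at $\infty$, and any limit occurs.
We take for this limit the $L$-fixed frame constructed above.
\end{proof}

\subsection{Tripods}

Let $n\in\Lambda$ be the class of $\cO_x$.
A \emph{tripod} consists of three piecewise smooth paths in $\Omega$ from a common point to
lifted cusps $g_1\infty$, $g_2\infty$ and $g_3\infty$, where $g_i\in G$.
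We require that the paths end along geodesic rays, that their images in $\fh$ are simple
and meet only at the starting point, and that the three cusps are distinct and in
anticlockwise order.

\begin{prop}\label{p tripod}
For every tripod, $D(g_1n,g_2n,g_3n)\ge0$.
\end{prop}

\begin{proof}
The limit $s_\infty$ of $s_\sigma$ at $\infty$ is fixed by $L$. Since $Hn=0$, we have
\[
n=(\text{unit})\cdot s_\infty(v_\infty+\e\vartheta),\qquad
\vartheta:=-\tfrac1{60}(0,H,0).
\]
Set $u_i:=g_iv_\infty$ and $\vartheta_i:=g_i\vartheta$, with indices modulo $3$.
Let $\gamma_i$ be the path in the tripod from the $i$-th cusp to the next one.
Proposition \ref{p frame} gives
\[
D(g_1n,g_2n,g_3n)=
\sum_i\Bigl(\frac{\chi(\vartheta_i,u_{i-1})}{\chi(u_i,u_{i-1})}
-\frac{\chi(\vartheta_i,u_{i+1})}{\chi(u_i,u_{i+1})}\Bigr)
+\sum_i\int_{\gamma_i}\frac{\chi(u_i,\eta\,u_{i+1})}{\chi(u_i,u_{i+1})}.
\]

Consider a term of the first sum. After applying $g_i^{-1}$, the vectors $u_{i+1}$ and
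$u_{i-1}$ are proportional to $w_b$ and $w_{b'}$ with real numbers $b<b'$.
Since $\chi(\vartheta,w_z)=z/6$, the term is $(b'-b)/6>0$.

In the second sum we may integrate the series $\eta=\sum\eta_\delta$ term by term.
Indeed, on a ray to $u_i=v_\infty$, the factor $\chi(u_i,w_z)\chi(w_z,u_{i\pm1})$ is
$O((\Im z)^2)$.
Fix $\delta$. The tripod cuts the disc into three sectors, and we may assume that
$p(\delta)$ is in the one bounded by $\gamma_3$.
Then $\gamma_1$ and $\gamma_2$ are homotopic in the punctured closed disc to boundary
arcs, say of angles $\theta_1$ and $\theta_2$.
The path $\gamma_3$ is homotopic to the reverse of their union.
We have $\chi(u(1),u(e^{it}))=2\sin^2(t/2)$. So the contribution of $\eta_\delta$ is
\[
\frac4{3\pi}\bigl(\Psi(\theta_1+\theta_2)-\Psi(\theta_1)-\Psi(\theta_2)\bigr),\qquad
\Psi(\theta):=\int_0^\theta
\frac{\sin^2\frac t2\,\sin^2\frac{\theta-t}2}{\sin^2\frac\theta2}\,dt.
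\]
For $t\le\theta<2\pi$, the quotient
\[
\sin\tfrac{\theta-t}2\big/\sin\tfrac\theta2=\cos\tfrac t2-\cot\tfrac\theta2\,\sin\tfrac t2
\]
is nonnegative and increasing in $\theta$.
So the part of $\Psi(\theta_1+\theta_2)$ over $[0,\theta_1]$ is at least $\Psi(\theta_1)$.
By symmetry, the remaining part is at least $\Psi(\theta_2)$.
Every contribution is therefore nonnegative.
\end{proof}

\subsection{Triangles}

\begin{prop}\label{p triangle}
Let $\cF_1,\cF_2,\cF_3$ be standard objects whose restrictions are $\sigma$-stable and not
all semirigid. Assume that $p(F_1),p(F_2),p(F_3)$ are the anticlockwise vertices of a
triangle $\Delta$ which contains $\sigma$ in its interior. Then
\[
D(\cF_1,\cF_2,\cF_3)\ge\tfrac12-\tfrac3{10}\Area(\Delta).
\]
\end{prop}

\begin{proof}
Write $D$ for the left-hand side. After shifts and formal twists, the classes $f_i$ of the
$\cF_i$ satisfy
\[
\la f_1,f_2\ra=k_3,\qquad\la f_3,f_1\ra=k_2,\qquad\la f_2,f_3\ra=k_1(1+\e D)
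\]
with real numbers $k_i>0$.
Set $K:=k_1k_2k_3$. Let $M>0$ be half the Gram determinant of the $v(F_i)$ with respect to
$\chi$, and set $R:=M/K$. We first prove
\begin{equation}\label{e R}
D\ge\tfrac12-\tfrac12R.
\end{equation}

If $F_i$ is semirigid, the segment from $\sigma$ to $p(F_i)$ ends at a lifted cusp
$g\infty$. By Lemmas \ref{l action}(3) and \ref{l standard}(3), $f_i$ is a unit multiple
of $gn$.
If $F_i$ is spherical, let $T_i\in G$ be the twist of $\cF_i$.
Lemma \ref{l action} gives a path from $\sigma$ to $T_i^{\pm1}\sigma$.
It runs towards $p(F_i)$, follows a small half-circle, and continues inside $T_i\Delta$.
We build tripods from these paths and their translates.

\medskip
\underline{Case of two cusps}:
We may assume that $F_1$ is the spherical object.
The triangles $\Delta$ and $T_1\Delta$ meet only at $p(F_1)$, so there is a tripod with
vectors $f_2$, $f_3$ and $T_1f_2$. By \eqref{e twist},
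\[
\la f_3,T_1f_2\ra=k_1(1-\e D)-\tau^{-1}k_2k_3,\qquad\la T_1f_2,f_2\ra=-\tau k_3^2.
\]
As $M=K-k_1^2$, we get $D(f_2,f_3,T_1f_2)=\frac12+(D-\frac12)/R$.
So \eqref{e R} follows from Proposition \ref{p tripod}.

\medskip
\underline{Case of one cusp}:
We may assume that $F_1$ is the semirigid object.
Moving $p(F_1)$ to $\infty$, we see that $T_2\Delta$, $\Delta$ and $T_3\Delta$ are
separated by two vertical lines.
So there is a tripod with vectors $f_1$, $u:=T_2^{-1}f_1$ and $u':=T_3f_1$.
We have $\la f_1,u\ra=-\tau k_3^2$, $\la u',f_1\ra=-\tau k_2^2$, and
\[
\la u,u'\ra=\tau^{-2}K(1+\e D)-\tau^{-1}(k_2^2+k_3^2).
\]
As $M=K-k_2^2-k_3^2$, we again get $D(f_1,u,u')=\frac12+(D-\frac12)/R$.

\medskip
\underline{Case of no cusp}:
Here $M=K-\sum k_i^2+4$. The numerical Grothendieck group of $S$ has discriminant $10$,
so $M\ge5$. The element $g:=T_1T_2T_3$ has determinant $-\tau^{-6}$ and trace
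\[
3-6\tau^{-1}+\tau^{-2}\textstyle\sum k_i^2-\tau^{-3}K(1+\e D)
=1-M+\e\bigl(M-1-K(D-\tfrac12)\bigr).
\]
Modulo $\e$, its eigenvalues are $-\lambda$, $-1$ and $-\lambda^{-1}$, where $\lambda>1$ and
$\lambda+\lambda^{-1}=M-2$. They are distinct, so $g$ is diagonalisable over $\R[\e]$.
By unitarity, the first and the last eigenvalue have a common slope $\alpha$.
The middle one has slope $-3-2\alpha$. So the $\e$-part of the trace is $3-\alpha(M-4)$.

Let $u_1$ be an eigenvector for the first eigenvalue, and set $u_3:=T_3u_1$ and
$u_2:=T_2u_3$. These vectors are isotropic, and $a(T_iu,u)=\frac12$ for isotropic $u$.
Hence
\[
D(u_1,u_2,u_3)=\frac32+\alpha=\frac12+\frac{K(D-\frac12)}{M-4}.
\]
It suffices to show that this number is nonnegative.

The half-turn $T_i$ exchanges the boundary points of $u_i$ and $u_{i+1}$.
So these points span an anticlockwise ideal triangle $\Theta$ with one vertex of $\Delta$ on
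each side. The translates of $\Theta$ by the three half-turns have disjoint interiors and
are arranged in a trivalent tree.
Consider the path $\sigma$, $T_1\sigma$, $T_1T_2\sigma$, $g\sigma,\dots$ and its two cyclic
analogues. They run through three different branches of this tree without backtracking, so
they are simple and disjoint.

Stop the first path at $g^k\sigma$. Continue it by the $g^k$-translate of a fixed path from
$\sigma$ to a general cusp beyond the first side of $\Theta$. Treat the other two paths in
the same way. We get a tripod for each $k$.
Up to units, its three vectors converge to $u_1$, $u_2$ and $u_3$ as $k\to\infty$.
Proposition \ref{p tripod} gives $D(u_1,u_2,u_3)\ge0$, and \eqref{e R} holds.

\medskip
It remains to show $R\le\frac35\Area(\Delta)$.
This is an inequality for arbitrary hyperbolic triangles, and by continuity we may assume
that no vertex is ideal. Then $k_i/2$ is the hyperbolic cosine of a side, and the classical
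area formula reads
\[
\sin^2\bigl(\Area(\Delta)/2\bigr)=M\big/\textstyle\prod(k_i+2).
\]
Set $q:=\frac23\sum k_i^{-1}\le1$. We have $\prod(1+2/k_i)\le(1+q)^3$ and
\[
R=1-\frac{\sum k_i^2}K+\frac4K\le1-\frac32q+\frac12q^3=(1-q)^2\Bigl(1+\frac q2\Bigr).
\]
It follows that
\[
\frac{R^2}{\sin^2(\Area(\Delta)/2)}=R\prod\Bigl(1+\frac2{k_i}\Bigr)
\le(1-q^2)^2(1+q)\Bigl(1+\frac q2\Bigr)\le e^{\frac32q-2q^2}\le e^{9/32}<\frac{36}{25}.
\]
This gives the required bound.
\end{proof}

\section{Admissible subcategories and exceptional objects}\label{s main}

\subsection{The extreme Harder--Narasimhan factors}

Let $E$ be an almost rigid object which is not $\sigma$-semistable.
Let $E^+$ and $E^-$ be its first and last Harder--Narasimhan factors.
Its \emph{width} is $W:=\phi(E^+)-\phi(E^-)>0$, and we set $d:=\lfloor W\rfloor$.
If $\sigma$ is general, then $E^+$ and $E^-$ are sums of copies of stable objects $A$ and
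$B$, by Lemma \ref{l Mukai}(2) and (S1).

\begin{lem}\label{l angle}
\begin{enumerate}
\item $\Hom(E^-[d],E^+)=0$.
\item If $\sigma$ is general, then $W\notin\Z$. The direction from $\sigma$ to $p(B)$ is
obtained from the direction to $p(A)$ by an anticlockwise rotation by $(d+1-W)\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
A comparison of phases shows that the natural maps
\[
\Hom(E^-[d],E^+)\to\Hom(E^-[d],E)\to\Hom(E[d],E)
\]
are injective. The last group is zero for $d>0$. For $d=0$, it is spanned by the identity,
which is not in the image. This proves (1).

If $\sigma$ is general and $W=d$, then $p(A)=p(B)$.
So $A\simeq B[d]$ by Lemma \ref{l Mukai}(2), which contradicts (1).
Hence $W\notin\Z$. By phases, Serre duality and (1), $\RHom(A,B)$ lies in degree $d+1$.
Thus $\chi(A,B[d+1])>0$, so that $v(A)$ and $v(B[d+1])$ are in the same cone.
Now (2) follows from (S1).
\end{proof}

Let $\Delta_\sigma$ be the triangle with vertices $\sigma$, $p(A)$ and $p(B)$.
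Let $\psi_\sigma\le\pi$ be the sum of its angles at $p(A)$ and $p(B)$.

\begin{prop}\label{p flow}
Let $\cE$ be standard, and let $\sigma$ be a general point at which $E$ is not semistable.
Then the interior of $\Delta_\sigma$ contains no hole, and $A$ and $B$ have standard
extensions such that
\[
I_\sigma:=m(\cA,\cE)+m(\cE,\cB)-a(\cA,\cB)+\tfrac3{10}\psi_\sigma\ge\tfrac12.
\]
\end{prop}

\begin{proof}
The number $I_\sigma$ is unchanged by formal twists. We use induction on $d$.

Move $\sigma$ at unit speed along a geodesic ray pointing into $\Delta_\sigma$.
Choose the ray so that it avoids the holes and the intersection points of distinct walls.
We stop at the first point $\sigma_1$ where $W=d$.

\medskip
\underline{Step 1. Before $\sigma_1$.}
Here the angle at $\sigma$ lies strictly between $0$ and $\pi$.
So $A$ and $B$ never change at the same time.
When one of them changes, its point stays on the same ray, by Lemma \ref{l angle}(2) and the
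continuity of $W$.
Thus the angle $\theta$ between the direction of motion and the direction to $p(A)$ is
continuous. It satisfies $\theta'\ge\sin\theta$, and the same holds for $B$.
The sum of these two angles reaches $\pi$ in finite time, so $\sigma_1$ exists.

Let $\sigma_*$ be a point before $\sigma_1$.
Let $A$ and $\wt A$ be the first stable factors just before and just after $\sigma_*$.
If $E^+$ has only one stable factor at $\sigma_*$ up to isomorphism, then $A=\wt A$ is that
factor. Otherwise it has a factor $F$ on the ray of $A$, and a factor $F'$ on the opposite
ray. We cross the wall towards the left of the ray of $F$.
So $\phi(F)<\phi(F')$ after the crossing, by (S1).
Hence $\wt A$ is a Kronecker object on the ray of $F$, and $F\subset\wt A\subset E^+$.
Before the crossing, $F$ has the larger phase, and therefore $A=F$.

In both cases $A$ is $\sigma_*$-stable, and $p(\wt A)$ equals $p(A)$ or lies beyond it on the
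same ray. The dual statements hold for $B$.

\medskip
\underline{Step 2. Absence of holes.}
By Step 1 and Lemma \ref{l action}(3), the two sides through $\sigma$ never run into a hole.
When $A$ or $B$ changes, the triangle grows.
So a hole in the interior of the triangle would stay there until $\sigma_1$.
This is impossible, as the triangle collapses onto its third side at $\sigma_1$.

\medskip
\underline{Step 3. The inequality just before $\sigma_1$.}
Set $P:=E^+$ and $Q:=E^-[d]$, taken at $\sigma_1$. If $d=0$, we set $P=Q=E$.
There is no nonzero non-invertible map $Q\to P$, by Lemma \ref{l angle}(1) and the
simplicity of $E$.

Consider a side of the wall through $\sigma_1$ on which the two extreme factors lie on
opposite rays. By Lemma \ref{l angle}(2), the width there is slightly larger than $d$.
By Lemmas \ref{l angle}(1) and \ref{l Kronecker}(2), both extreme factors are then
$\sigma_1$-stable.
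This applies just before $\sigma_1$. So $F:=A\subset P$ and the quotient $F':=B[d]$ of $Q$ are
the two $\sigma_1$-stable factors.

Just after $\sigma_1$ we have $\phi(F)<\phi(F')$.
If the extreme factors were again on opposite rays, then $F'$ would be a subobject of $P$, and
$F$ would be a quotient of $Q$. A spherical one among $F$ and $F'$ would give a nonzero
non-invertible map $Q\to P$. So only two possibilities remain just after $\sigma_1$.
\begin{itemize}
\item $d=0$ and $E$ is stable. Then $E$ is a Kronecker object other than $F$ and $F'$.
\item $d>0$, the width is slightly smaller than $d$, and the extreme factors $\wt A$ and
$\wt B[d]$ are Kronecker objects on one ray, with $\phi(\wt A)<\phi(\wt B[d])$.
\end{itemize}
Normalise the extensions as in Lemma \ref{l Kronecker}(3).
If there is a semirigid factor, we start from $\cE$ or from the extension given by induction.
Extensions of spherical objects are unique up to twist by Lemma \ref{l standard}(1).

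We claim that $m(\cF,\cE)+m(\cE,\cF'[-d])\ge0$.
In the first case, this is part of Lemma \ref{l Kronecker}(3).
In the second case, the induction hypothesis gives
\[
m(\wt\cA,\cE)+m(\cE,\wt\cB)\ge\tfrac12+a(\wt\cA,\wt\cB)-\tfrac3{10}\pi\ge1-\tfrac3{10}\pi>0.
\]
Now $\Hom(\wt A,E)\otimes\wt A$ is a subobject of $P$, and the dual statement holds for $Q$.
So \eqref{e compose} applies to $F\to\wt A\to E$ and to $E\to\wt B\to F'[-d]$, and the claim
follows.
Since $a(\cF,\cF')=-\frac12$, we obtain $I_\sigma\ge\frac12$ just before $\sigma_1$.

\medskip
\underline{Step 4. Going back.}
We show that $I_\sigma$ does not decrease when we move backwards along the ray.
While $A$ and $B$ are constant, only $\psi_\sigma$ changes, and it increases.

Suppose that $\wt A$ is replaced by $A$ at $\sigma_*$.
Let $A=P_0,P_1,\dots,P_k=\wt A$ be the consecutive Kronecker objects on this ray, with
extensions as in Lemma \ref{l Kronecker}(3).
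By \eqref{e compose}, $m(\cP_0,\cE)\ge m(\cP_k,\cE)$.
By Step 2 and Lemma \ref{l visible}, the objects $P_i$ and $B$ are stable on the interior of
the triangle with vertices $\sigma_*$, $p(\wt A)$ and $p(B)$.
So Proposition \ref{p triangle} applies to the triangle $\Delta_i$ of
$(\cP_i,\cP_{i+1},\cB)$. Since $a(\cP_i,\cP_{i+1})=\frac12$, it gives
\[
-a(\cP_i,\cB)\ge-a(\cP_{i+1},\cB)-\tfrac3{10}\Area(\Delta_i).
\]
By Gauss--Bonnet, $\psi_\sigma$ increases by exactly $\sum_i\Area(\Delta_i)$.
Thus $I_\sigma$ does not decrease. The argument for a change of $B$ is dual.
\end{proof}

\begin{thm}\label{t one sheaf}
Let $\cE$ be a standard object. Assume that the cohomology sheaves of its restriction to the
section $y$ are trivial vector bundles. Then at most one cohomology sheaf of $E$ has positive
rank.
\end{thm}

\begin{proof}
Suppose that two of them have positive rank.
If the last nonzero cohomology sheaf is torsion, then it is a skyscraper and all the others are
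locally free, by Lemma \ref{l Mukai}(2).
In that case, the last cohomology sheaf of $E^\vee$ has positive rank.
Replacing $\cE$ by $\cE^\vee$ if necessary, we may assume that the last cohomology sheaf of $E$
has positive rank.

Take a general geometric point $\sigma$ over $\beta+i\omega$ as in (S3).
Then $B$ has nonzero rank. So does $A$, because otherwise $p(A)=\infty$, and $p(B)$ would lie
clockwise from $p(A)$, contrary to Lemma \ref{l angle}(2).
Let $\cA$ and $\cB$ be as in Proposition \ref{p flow}.
Their restrictions to the section $y$ are shifts of vector bundles, say of slopes $\mu_\cA$ and
$\mu_\cB$.

Let $W_\cA$ be a subbundle which computes $m(\cA,\cE)$.
Complexes on $\P^1$ split, so there is a map $\pi^*W_\cA\otimes\cA\to\cE$.
On the first cohomology sheaf, it is injective at the general point $y$ of $C\subset S$.
Restricting to the section, we get an injection into a trivial bundle.
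Hence $m(\cA,\cE)+\mu_\cA\le0$. Dually, $\mu_\cB-m(\cE,\cB)\ge0$.
We have $a(\cA,n)=\frac12-\mu_\cA$ and $a(\cB,n)=\frac12-\mu_\cB$. Therefore
\begin{equation}\label{e final}
\tfrac12\le I_\sigma\le-D(n,\cA,\cB)+\tfrac3{10}\psi_\sigma.
\end{equation}
The number $D(n,\cA,\cB)$ does not depend on $\omega\gg0$, by Lemma \ref{l standard}.
Let $\omega\to\infty$. Lemma \ref{l angle}(2) gives $\Re p(A)\le\Re p(B)$.

Assume that this inequality is strict. Let $\Delta$ be the triangle with vertices $\infty$,
$p(A)$ and $p(B)$.
For $\omega\gg0$, the interiors of $\Delta$ and $\Delta_\sigma$ have a common point with
$\Im z>1$. The objects $k(x)$, $A$ and $B$ are stable there, by Proposition \ref{p flow} and
Lemma \ref{l visible}. So $D(n,\cA,\cB)\ge\frac12-\frac3{10}\Area(\Delta)$ by
Proposition \ref{p triangle}.
Since $\psi_\sigma$ tends to $\pi-\Area(\Delta)$, the inequality \eqref{e final} gives
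$1\le\frac3{10}\pi$, which is false.

Assume that equality holds. By Lemma \ref{l angle}(2), $p(B)$ is a hole and $p(A)$ is the cusp
below it. Thus $B$ is a shift of a spherical bundle $F$, and $A$ is a shift of a stable
semirigid sheaf of the same slope.
On the vertical line above $p(B)$, the stable factors of $A$ are shifts of $F$ and of one
skyscraper $k(x')$. As $A$ is a simple sheaf up to shift, it is a shift of $T_Fk(x')$.
By Lemma \ref{l standard}(3), the class of $\cA$ is a unit multiple of $T_\cB n$.
Now \eqref{e twist} gives $D(n,\cA,\cB)=\frac12$, and \eqref{e final} again gives
$1\le\frac3{10}\pi$.
\end{proof}

\subsection{Exceptional objects}

\begin{thm}\label{t exceptional}
Every exceptional object $E_X\in\sD(X)$ is a shift of a $\mu$-stable vector bundle.
\end{thm}

\begin{proof}
The standard object $\rho^*E_X$ has locally free cohomology sheaves.
They are trivial along the section $y$, which $\rho$ contracts.
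By Theorem \ref{t one sheaf}, only one of them is nonzero.
Hence $E_X$ is a shift of a vector bundle.
Its restriction to $S$ is spherical, and so $\mu$-stable. Therefore the bundle on $X$ is
$\mu$-stable.
\end{proof}

\subsection{Non-existence of phantoms}

\begin{thm}\label{t phantom}
Every nonzero admissible subcategory $\sA\subset\sD(X)$ contains an object of nonzero rank.
\end{thm}

\begin{proof}
Suppose that all objects of $\sA$ have rank zero.
The component of $\cO_X$ in $\sA^\perp$ then has rank one, and hence full support.
Every nonzero object with finite support has a nonzero map to a shift of this component.
So $\sA$ contains no nonzero object with finite support.

For a point $b\in X$, let $K_b\in\sA$ be the image of $k(b)$ under the right adjoint of the
inclusion of $\sA$. By the definition of the twist,
\[
\cE:=T_{\sA}(\cO_x)\simeq\Cone(\rho^*K_x\to\cO_x).
\]
This standard object satisfies the hypothesis of Theorem \ref{t one sheaf}, and it has rank
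zero. Hence all cohomology sheaves of $E$ are torsion.
By Lemma \ref{l Mukai}(2), $E$ is a shift of a skyscraper sheaf.

By Lemma \ref{l standard}(3), a shift of $T_{\sA}$ sends each $\cO_S(k)$ to $\cO_S(k+c)$.
It therefore sends all skyscraper sheaves on $S$ to skyscraper sheaves.
So it is the composite of a line bundle twist and an automorphism of $S$
\cite[Corollary 5.23]{Huy06}.
A K3 surface of Picard number one and degree $10$ has no non-trivial automorphism
\cite[Corollary 15.2.12]{Huy16}.
Since $T_{\sA}k(b)\simeq\Cone(K_b|_S\to k(b))$, it follows that $K_b|_S$ is supported at $b$
for every $b\in S$.

Let $Z$ be an irreducible component of the support of a generator of $\sA$.
It has positive dimension, since $\sA$ is closed under direct summands.
As $S$ is ample and very general, there is a point $b\in Z\cap S$ such that $(b,S)$ is a very
general point of the incidence variety in $Z\times U$.
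In particular, $S$ is general among the members of $|2H|$ through $b$.
It thus meets each positive-dimensional component of the support of $K_b$ in a point other
than $b$. Hence $K_b$ has finite support, and so $K_b=0$.
This means $k(b)\in\sA^\perp$, which contradicts $b\in Z$.
\end{proof}

\end{document}
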